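\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Uniqueness of the critical catenoid]{A uniqueness result for free boundary minimal catenoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textsl{Mathematics Subject Classification:} Primary 53A10; Secondary 58J50, 52A39.}

\begin{abstract}
We prove the conjecture of Fraser and Li that the critical catenoid is the only embedded free boundary minimal annulus in the Euclidean unit ball, and we show that every embedded free boundary minimal surface of genus zero has first Steklov eigenvalue one. For annuli it suffices that the two boundary curves be simple, and rotational symmetry also holds in all geodesic balls of $S^3$ of radius less than $\pi/2$.
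\end{abstract}

\maketitle

\section{Introduction}

A compact surface in the unit ball $B^3\subset\R^3$ is a \textsl{free boundary minimal surface} if it is minimal and meets the unit sphere orthogonally along its boundary. The theory of these surfaces runs parallel to that of closed minimal surfaces in $S^3$. The great sphere corresponds to the equatorial disc, which by a theorem of Nitsche \cite{Nit85} is the only example of disc type. The Clifford torus corresponds to the \textsl{critical catenoid}, the portion $|v|\le v_*$ of
\[
F_c(u,v)=(c\cosh v\cos u,\ c\cosh v\sin u,\ cv),\qquad v_*\tanh v_*=1,\quad c=(v_*\cosh v_*)^{-1}.
\]
The role of the first eigenvalue of the Laplacian is played by the first Steklov eigenvalue
\[
\sigma_1(\Sigma)=\inf\Big\{\int_\Sigma|\nabla f|^2\ :\ \int_{\partial\Sigma}f=0,\ \int_{\partial\Sigma}f^2=1\Big\}.
\]
The coordinate functions show that $\sigma_1\le1$ on every free boundary minimal surface, and Fraser and Schoen determined the annuli for which equality holds:

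\begin{theorem}\label{thm:FS}\cite{FS16}
A free boundary minimal annulus in $B^3$ with $\sigma_1=1$ is congruent to the critical catenoid.
\end{theorem}

Fraser and Li \cite{FL14} conjectured that the critical catenoid is the only \textsl{embedded} free boundary minimal annulus in $B^3$. This is the analogue of the Lawson conjecture, proved by Brendle \cite{Bre13}. They also conjectured that $\sigma_1=1$ for every embedded free boundary minimal surface, and they proved $\sigma_1\ge 1/2$. Uniqueness has been obtained under symmetry assumptions: by McGrath \cite{McG18} for annuli with three orthogonal planes of symmetry, by Kusner and McGrath \cite{KM24} for antipodally symmetric annuli, and by Seo \cite{Seo21} for annuli with two planes of symmetry. It is also known if the annulus is foliated by spherical curvature lines \cite{FHM23}, or if its support function has infinitely many critical points \cite{EM23}. The same problem in geodesic balls of $S^3$ has been studied by Lima and Menezes \cite{LM23}, who extended Theorem \ref{thm:FS} to that setting. We know of no earlier solution without additional hypotheses, although we cannot vouch for the most recent preprints on the subject.

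Our proof shares an ingredient with the work of Carlotto and Mondino \cite{CM17}. They rule out certain minimal deformations of a catenoid in asymptotically Schwarzschildean spaces by integrating against $\psi_0=1-v\tanh v$, the Jacobi function generated by dilations. The obstruction then appears as the integral of a square against a positive weight. Now, the critical catenoid is exactly the region where $\psi_0\geq0$, and on any free boundary minimal surface the Jacobi function $\psi$ of dilations vanishes along the boundary. Having no perturbation parameter, we use $\psi$ in two steps. First, integration against $\psi$ shows that it cannot change sign on the annuli under consideration. Second, this sign allows us to pass to the quotient of $\R^3\setminus\{0\}$ by dilations, and to transplant the Steklov problem to $S^2$. There it becomes Minkowski's quadratic inequality for a suitable convex body, and eigenvalues in $(0,1)$ are obstructed, once again, by the integral of a square against a positive weight.

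Let $\B$ denote either the closed unit ball of $\R^3$ or a closed geodesic ball of radius $R$ in the unit sphere $S^3$. We say that an immersion has \textsl{simple boundary curves} if it is injective on each boundary component; different components may intersect. Our main results are the following.

\begin{theorem}\label{thm:main}
An immersed free boundary minimal annulus in $B^3$ with simple boundary curves is congruent to the critical catenoid. In particular, this holds for every embedded free boundary minimal annulus.

In a geodesic ball of $S^3$ of radius $R<\pi/2$, an immersed free boundary minimal annulus with simple boundary curves is an embedded surface of revolution about a geodesic through the center.
\end{theorem}

\begin{theorem}\label{thm:steklov}
Let $\Sigma\subset B^3$ be an embedded free boundary minimal surface of genus zero, with any number of boundary components. Then $\sigma_1(\Sigma)=1$, and the first eigenspace is spanned by the coordinate functions.
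\end{theorem}

Some comments on these statements are in order.

\begin{remark}
The hypotheses of Theorem \ref{thm:main} cannot be dropped. Fern\'andez, Hauswirth and Mira \cite{FHM23} constructed immersed free boundary minimal annuli in $B^3$ which are not rotational. They also found embedded non-rotational minimal annuli meeting the sphere at a constant angle different from $\pi/2$. Embedded non-rotational free boundary annuli of non-zero constant mean curvature exist as well \cite{CFM22}.
\end{remark}

\begin{remark}
Several ingredients are due to others. That embedded surfaces of genus zero are radial graphs was shown in \cite{KM24,MZ24}, using the two-piece property of \cite{LM21}. Proposition \ref{pro:mink} is Minkowski's inequality in Hilbert's spectral form, and we prove it by the Bochner method of Shenfeld and van Handel \cite{SvH19}. A discrete version, for planar graphs, underlies the work of Lov\'asz \cite{Lov01} and Izmestiev \cite{Izm10}. The passage from the eigenvalue bound to rotational symmetry follows \cite{FS16,LM23}, and is included for completeness. What we add is the observation that the Steklov form of a radial graph is a mixed volume, together with a similar use of the Gauss map in Lemma \ref{lem:signannulus}.
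\end{remark}

\begin{remark}
The method is tied to genus zero, so we do not prove the conjecture on $\sigma_1$ in positive genus. Nor do we treat balls in hyperbolic space, where the term $\cS(Y_0)$ in \eqref{eq:energy} enters with the opposite sign.
\end{remark}

Section \ref{sec:app} contains three applications. They concern Yau's conjecture on the first eigenvalue, an overdetermined problem on $S^2$, and the Morse index in genus zero.

\section{Setting and background}\label{sec:setup}

\subsection{Free boundary minimal surfaces}

We write points of $\R^4$ as $X=(x_0,x)$ with $x=(x_1,x_2,x_3)$, and we treat two cases at once:
\begin{itemize}
\item $\kappa=0$, $\B=\{x_0=1,\ |x|\le1\}$ and $\beta=1$;
\item $\kappa=1$, $\B=\{X\in S^3: x_0\ge\cos R\}$ with $0<R\le\pi/2$, and $\beta=\cot R$.
\end{itemize}
Throughout, $\Sigma$ is a compact, connected, orientable surface with non-empty boundary. The map $X:\Sigma\to\B$ is a smooth minimal immersion with $X^{-1}(\partial\B)=\partial\Sigma$, meeting $\partial\B$ orthogonally. We denote by $N=(N_0,\nu)$ a unit normal, by $A=dN$ the shape operator, and by $\eta$ the outward conormal. Then
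\begin{equation}\label{eq:basic}
\Delta X+2\kappa X=0,\quad \Delta N+|A|^2N=0\quad\text{on }\Sigma,\qquad \partial_\eta x=\beta x\quad\text{on }\partial\Sigma .
\end{equation}
On $H^1(\Sigma)$ we consider the quadratic forms
\[
\cS(f)=\int_\Sigma\big(|\nabla f|^2-2\kappa f^2\big)-\beta\int_{\partial\Sigma}f^2,\qquad \cQ(f)=\cS(f)-\int_\Sigma|A|^2f^2 .
\]
The latter is the second variation of area. By \eqref{eq:basic} the functions $x_1,x_2,x_3$ lie in the kernel of $\cS$, and clearly $\cS(1)<0$.

\subsection{The dilation function}\label{subs:dil}

Let $Z$ be the radial conformal vector field of $\B$, that is, $Z=(0,x)$ if $\kappa=0$ and $Z=x_0X-(1,0)$ if $\kappa=1$. In both cases $|Z|=|x|$. We set
\[
\psi=Z\cdot N,\qquad n=\frac{x}{|x|}\quad(\text{where }x\neq0).
\]
The fibers of the ambient map $X\mapsto x/|x|$ are the integral curves of $Z$. Hence, near any point where $\psi\ne0$, the map $n:\Sigma\to S^2$ is defined and is a local diffeomorphism. Moreover
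\begin{equation}\label{eq:psi}
\nabla\psi=A(Z^\top),\quad \Delta\psi+|A|^2\psi=0\quad\text{on }\Sigma,\qquad\psi=0\quad\text{on }\partial\Sigma.
\end{equation}

Along $\partial\Sigma$ we have $Z=|x|\eta$. If $T$ is a unit tangent to $\partial\Sigma$, then \eqref{eq:psi} gives $A\eta\cdot T=0$. Thus $AT=kT$ and $A\eta=-k\eta$ for some function $k$. Along $\partial \Sigma$ the vectors $n,T,\nu$ form an orthonormal frame of $\R^3$, and
\begin{equation}\label{eq:bdry}
\partial_Tn=\frac{T}{|x|},\qquad\partial_T\nu=kT,\qquad\partial_\eta\nu=-kx_0n,\qquad\partial_\eta\psi=-|x|k .
\end{equation}
So the spherical curve $n|_{\partial\Sigma}$ has unit normal $\nu$ and geodesic curvature $|x|k$.

We recall a classical fact about curves. A simple closed curve in $S^2$ with nowhere vanishing geodesic curvature bounds a strictly convex domain $D$. Its outward unit normal traces, exactly once, the boundary of the strictly convex \textsl{polar domain} $\{y\in S^2: y\cdot z\le0\text{ for all }z\in D\}$.

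\begin{lemma}\label{lem:hopf}
Let $\Sigma$ be an annulus, with coordinates $(s,\theta)\in[0,\ell]\times S^1$ in which the metric is $g=\lambda^2(ds^2+d\theta^2)$. Then the second fundamental form equals $q(d\theta^2-ds^2)$ for a constant $q\neq0$. In particular $|A|$ and $k$ vanish nowhere.
\end{lemma}

\begin{proof}
Since $A$ is a trace-free Codazzi tensor, $A_{ss}-iA_{s\theta}$ is holomorphic. It is real on the boundary, hence constant. If it vanished, $X$ would be a covering of a totally geodesic disc, which is impossible for an annulus.
\end{proof}

\subsection{Nodal sets}

We need the following observation of Cheng \cite{Che76}.

\begin{lemma}\label{lem:cheng}
Let $\Sigma$ have genus zero, and let $f\not\equiv0$ solve $\Delta f+2\kappa f=0$. If $\{f>0\}$ and $\{f<0\}$ are connected, then $f$ and $\nabla f$ have no common zero in the interior of $\Sigma$.
\end{lemma}

\begin{proof}
Around a common zero there are at least four sectors, in which $f$ has alternating signs. Joining two positive sectors inside $\{f>0\}$, we get a Jordan curve through that point on which $f\geq0$. In genus zero this curve separates two negative sectors, a contradiction.
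\end{proof}

We shall also use the \textsl{two-piece property} of Lima and Menezes \cite{LM21}. It states that an embedded free boundary minimal surface in $B^3$, other than an equatorial disc, has connected intersection with each open half-space $\{a\cdot x>0\}$. The original result, due to Ros \cite{Ros95}, states that a closed embedded minimal surface in $S^3$, other than a great sphere, has connected intersection with each open hemisphere.

\subsection{Notation}

A quadratic form and its bilinear form are denoted by the same letter. The index is the largest dimension of a subspace on which the form is negative definite. If $\cB$ has index at most one and $\cB(e)<0$, then
\begin{equation}\label{eq:lorentz}
\cB(e,f)=0\quad\Longrightarrow\quad\cB(f)\ge0,\ \text{ with equality only if }f\in\ker\cB .
\end{equation}

Points of $S^2$ are denoted by $y=(y_1,y_2,y_3)$ and the round metric by $g_0$. For a function $u$ and a symmetric $2$-tensor $B$ on $S^2$ we put
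\[
D^2u=\nabla^2u+ug_0,\qquad B^*=(\tr B)g_0-B .
\]
Note that $B^{**}=B$, that $\langle B,C^*\rangle$ is symmetric in $B$ and $C$, and that $\langle B,B^*\rangle=2\det B$. Moreover $B$ is a Codazzi tensor if and only if $B^*$ is divergence-free. The tensor $D^2u$ is the differential of the map $\nabla u+uy:S^2\to\R^3$, and it is always a Codazzi tensor.

By a \textsl{stress} we mean an integrable field $\tau$ of positive semidefinite symmetric $2$-tensors on $S^2$. To a stress we associate the form
\[
\cM_\tau(u,w)=\int_{S^2}\big(\tau(\nabla u,\nabla w)-(\tr\tau)\,uw\big),\qquad u,w\in C^\infty(S^2).
\]
We call $\tau$ \textsl{balanced} if $y_1,y_2,y_3$ lie in the kernel of $\cM_\tau$.

\section{A global uniqueness result}

\subsection{Preliminaries on maps to the sphere}

The next two lemmas allow us to transplant quadratic forms from $\Sigma$ to $S^2$.

\begin{lemma}\label{lem:inj}
Let $p:\Sigma\to S^2$ be a smooth map which is a local diffeomorphism in the interior and an embedding on each boundary component. Then $p$ is injective, and the functions $u\circ p$ with $u\in C^\infty(S^2)$ are dense in $H^1(\Sigma)$.
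\end{lemma}

\begin{proof}
Let $\Gamma$ be a boundary component. Take Fermi coordinates $(s,d)$ around $p(\Gamma)$, with $d$ the signed distance. If $t$ is the distance to $\Gamma$ in $\Sigma$, then $(s\circ p,t)$ are coordinates on a collar of $\Gamma$. In these coordinates $p(s,t)=(s,d(s,t))$, where $d(s,0)=0$ and $\partial_td\neq0$ for $t>0$. Hence $p$ maps the collar homeomorphically onto a one-sided collar of $p(\Gamma)$.

Attach to $\Sigma$, along $\Gamma$, the disc that $p(\Gamma)$ bounds on the other side. Doing so for every $\Gamma$, we extend $p$ to a local homeomorphism from a closed connected surface to $S^2$. This is a covering map, hence a homeomorphism.

For the second claim, consider the smooth functions on $\Sigma$ which depend only on $s$ near each boundary component. They are all of the form $u\circ p$. Given $f\in C^\infty(\Sigma)$ and a cut-off function $\chi$ equal to one near $0$, the function $f+\chi(t/\delta)\big(f(s,0)-f(s,t)\big)$ is of this type. Its gradient is bounded uniformly in $\delta$, so it converges to $f$ in $H^1(\Sigma)$ as $\delta\to0$.
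\end{proof}

\begin{lemma}\label{lem:push}
Let $\Phi:\Sigma\to\R^3\setminus\{0\}$ be a smooth solution of $\Delta\Phi+P\Phi=0$, where $P$ is a function. Put $\rho=|\Phi|$, and assume that $p=\Phi/\rho$ is as in Lemma \ref{lem:inj}. Then there is a stress $\tau_\Phi$ such that, for all $u\in C^\infty(S^2)$ and $f=\rho\,(u\circ p)$,
\begin{equation}\label{eq:push}
\int_\Sigma\big(|\nabla f|^2-Pf^2\big)-\int_{\partial\Sigma}(\partial_\eta\log\rho)f^2=\cM_{\tau_\Phi}(u).
\end{equation}
\end{lemma}

\begin{proof}
Set $\tau_\Phi=\rho^2\,dp\,(dp)^{t}/|\det dp|$ on the image of the interior of $\Sigma$, and $\tau_\Phi=0$ elsewhere. This tensor is positive semidefinite, and $\int_{S^2}\tr\tau_\Phi=\int_\Sigma\rho^2|\nabla p|^2<\infty$. The scalar product of the equation with $p$ gives $\Delta\rho+P\rho=\rho|\nabla p|^2$. Integrating by parts, we find that the left-hand side of \eqref{eq:push} equals
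\[
\int_\Sigma\rho^2\big(|\nabla(u\circ p)|^2-|\nabla p|^2(u\circ p)^2\big).
\]
By a change of variables, this is $\cM_{\tau_\Phi}(u)$.
\end{proof}

\subsection{Balanced stresses and convex bodies}

\begin{proposition}\label{pro:mink}
If $\tau$ is a balanced stress, then $\cM_\tau$ has index at most one.
\end{proposition}

\begin{proof}
Let $W$ be a smooth tangent vector field on $S^2$, with Cartesian components $W_i$. Since $y\cdot W=0$,
\[
0=\sum_{i=1}^3\cM_\tau(y_i,W_i)=\int_{S^2}\langle\tau,\nabla W\rangle .
\]
So $\tau$ is weakly divergence-free. Average the rotated copies of $\tau$ against a smooth non-negative approximate identity on $SO(3)$, and add a small positive multiple of $g_0$. This approximates $\tau$ in $L^1$ by smooth, positive definite, divergence-free tensors. If $\cM_\tau$ were negative definite on a two-dimensional space of smooth functions, the same would hold for these approximations. We may therefore assume that $\tau$ is smooth and positive definite.

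Consider the $\R^3$-valued one-form $e\mapsto\tau^*e$ on $S^2$. Its exterior derivative has no tangential part because $\tau^*$ is a Codazzi tensor, and no normal part because $\tau^*$ is symmetric. Hence it equals $d\xi$ for some $\xi:S^2\to\R^3$. The function $h=\xi\cdot y$ satisfies $\xi=\nabla h+hy$, so that
\[
D^2h=\tau^*>0 .
\]
Thus $h$ is the support function of a smooth convex body. Adding a constant vector to $\xi$, we may assume that this body contains the origin in its interior, that is, $h>0$.

The trilinear form
\[
V(u_1,u_2,u_3)=\int_{S^2}u_1\,\langle D^2u_2,(D^2u_3)^*\rangle
\]
is symmetric in its last two arguments. It is also symmetric in the first two, because $(D^2u_3)^*$ is divergence-free. Now let
\[
Lu=\frac{h}{2\det\tau}\,\langle\tau,D^2u\rangle,\qquad dm=\frac{2\det\tau}{h}\,dvol_{g_0}.
\]
The operator $L$ is elliptic and self-adjoint on $L^2(m)$, with
\[
(Lu,u)_m=-\cM_\tau(u)=V(u,u,h)=V(h,u,u)=2\int_{S^2}h\det D^2u .
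\]
Put $B=\tau^{1/2}(D^2u)\tau^{1/2}$ and let $\mathring B$ be its trace-free part. Then
\begin{equation}\label{eq:square}
\|Lu\|_m^2-(Lu,u)_m=\int_{S^2}\frac{h}{2\det\tau}\big((\tr B)^2-4\det B\big)=\int_{S^2}\frac{h}{\det\tau}\,|\mathring B|^2\ \ge\ 0 .
\end{equation}
Hence every eigenvalue $\mu$ of $L$ satisfies $\mu^2\ge\mu$. On the other hand $Lh=h$ and $h>0$, so $1$ is the largest eigenvalue of $L$ and it is simple. All other eigenvalues are therefore non-positive, which is the assertion.
\end{proof}

We apply this first to the position vector.

\begin{proposition}\label{pro:index1}
Suppose that $\Sigma$ has simple boundary curves and that $\psi$ has no zero in the interior. Then $n:\Sigma\to S^2$ is injective, the form $\cS$ has index one, and $x_1,x_2,x_3$ are a basis of its kernel.
\end{proposition}

\begin{proof}
By Subsection \ref{subs:dil}, the map $n$ is defined on all of $\Sigma$ and satisfies the hypotheses of Lemma \ref{lem:inj}. So it is injective and $\Sigma$ has genus zero. Apply Lemma \ref{lem:push} with $\Phi=x$ and $P=2\kappa$. Since $\partial_\eta\log|x|=\beta$, we obtain
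\[
\cS\big(|x|\,(u\circ n)\big)=\cM_{\tau_x}(u).
\]
The function $u=y_i$ corresponds to $x_i\in\ker\cS$, so the stress $\tau_x$ is balanced. By Proposition \ref{pro:mink} and the density statement in Lemma \ref{lem:inj}, the index of $\cS$ is at most one. It equals one because $\cS(1)<0$.

It follows that $0$ is the second eigenvalue of $-\Delta-2\kappa$ with the boundary condition $\partial_\eta f=\beta f$. By Courant's theorem, every non-zero $f\in\ker\cS$ has exactly one positive and one negative nodal domain. By Lemma \ref{lem:cheng}, an element of $\ker\cS$ is then determined by its value and gradient at one interior point. Thus $\dim\ker\cS\le3$. Finally, $x_1,x_2,x_3$ are linearly independent because $n(\Sigma)$ has non-empty interior.
\end{proof}

\subsection{The sign of the dilation function}

We verify the hypothesis on $\psi$ in two situations. The first is the argument of \cite{KM24,MZ24}.

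\begin{lemma}\label{lem:signtwopiece}
Suppose that $\Sigma$ has genus zero, is not totally geodesic, and that $\{a\cdot x>0\}\subset\Sigma$ is connected for every $a\in\R^3\setminus\{0\}$. Then $\psi$ has no zero in the interior.
\end{lemma}

\begin{proof}
At an interior zero of $\psi$ we have $N=(0,a)$ with $a\cdot x=0$. The function $a\cdot x$ then vanishes at that point together with its gradient. It is not identically zero, and this contradicts Lemma \ref{lem:cheng}.
\end{proof}

For annuli no embeddedness is needed, because Proposition \ref{pro:mink} also applies to the Gauss map.

\begin{lemma}\label{lem:signannulus}
Suppose that $\Sigma$ is an annulus with simple boundary curves, and that $R<\pi/2$ if $\kappa=1$. Then $\psi$ has no zero in the interior.
\end{lemma}

\begin{proof}
If $e_1,e_2$ is an orthonormal frame of $\Sigma$, then $\det(\nu,dx(e_1),dx(e_2))=\pm x_0$. This is obvious for $\kappa=0$. For $\kappa=1$ the determinant is a cofactor of the orthogonal matrix with columns $X,N,dX(e_1),dX(e_2)$. By Lemma \ref{lem:hopf},
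\[
\det\big(\nu,d\nu(e_1),d\nu(e_2)\big)=\pm x_0\det A\neq0 ,
\]
so $p=\nu/|\nu|$ is a local diffeomorphism up to the boundary. Each boundary curve is simple and has $k\ne0$, so $p=\nu$ is injective on it by Subsection \ref{subs:dil}. By Lemma \ref{lem:inj}, $p$ is an embedding.

Let $K$ be the closure of $S^2\setminus p(\Sigma)$, and let $\gamma>0$ be the constant value of $x_0$ on $\partial\Sigma$. For $u\in H^1(S^2)$ set
\[
\cG(u)=\int_\Sigma\big(|\nabla f|^2-|A|^2f^2\big)+\gamma\int_K\big(|\nabla u|^2-2u^2\big),\qquad f=|\nu|\,(u\circ p).
\]
Since $|\nu|^2=1-\kappa\psi^2$, we have $|\nu|=1$ and $\partial_\eta|\nu|=0$ on $\partial\Sigma$. Lemma \ref{lem:push}, with $\Phi=\nu$ and $P=|A|^2$, shows that $\cG=\cM_\tau$ on smooth functions, where $\tau=\tau_\nu+\gamma\,\mathbf 1_K\,g_0$.

We claim that $\tau$ is balanced. Let $\zeta$ be the outward conormal of $K$. By \eqref{eq:basic},
\[
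\cG(y_i,w)=\int_{\partial\Sigma}(\partial_\eta\nu_i)\,(w\circ p)+\gamma\int_{\partial K}\zeta_i\,w .
\]
By \eqref{eq:bdry}, the vector $\partial_\eta\nu=\partial_\eta p$ has length $\gamma|k|$ and is orthogonal to $\partial K$. It points into $K$, so it equals $-\gamma|k|\zeta$. Since $p$ multiplies boundary length by $|k|$, the two integrals cancel. This proves the claim. By Proposition \ref{pro:mink} and density, $\cG$ has index at most one on $H^1(S^2)$. Note also that $\cG(1)=-\int\tr\tau<0$.

Suppose now that $\psi=\psi^+-\psi^-$ changes sign. Let $u_\pm\in H^1(S^2)$ be the functions which vanish on $K$ and correspond to $f=\psi^\pm$. Integrating \eqref{eq:psi} against $\psi^\pm$, we see that $\cG$ vanishes identically on their span. Choose a non-zero combination $u=\alpha_+u_+-\alpha_-u_-$ with $\cG(1,u)=0$. By \eqref{eq:lorentz}, $u\in\ker\cG$. Thus $f=\alpha_+\psi^+-\alpha_-\psi^-$ solves $\Delta f+|A|^2f=0$ in the interior, and unique continuation gives $\alpha_+=\alpha_-\ne0$. But then, for every $w$,
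\[
0=\cG(u,w)=\alpha_+\int_{\partial\Sigma}(\partial_\eta\psi)\,(w\circ p),
\]
whereas $\partial_\eta\psi=-|x|k\neq0$. So $\psi$ does not change sign. As $\psi\not\equiv0$, the conclusion follows from the strong maximum principle.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:steklov}]
The statement is classical for an equatorial disc. Otherwise, the two-piece property and Lemma \ref{lem:signtwopiece} show that Proposition \ref{pro:index1} applies. Here $\cS(1,f)=-\int_{\partial\Sigma}f$. So \eqref{eq:lorentz} says that $\int_\Sigma|\nabla f|^2\ge\int_{\partial\Sigma}f^2$ whenever $\int_{\partial\Sigma}f=0$, with equality exactly for linear functions of $x$.
\end{proof}

For embedded annuli in $B^3$, uniqueness now follows from Theorem \ref{thm:FS}. We give the argument in a form which covers all the cases of Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
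By Lemma \ref{lem:signannulus}, Proposition \ref{pro:index1} applies. In particular $n$ is injective, so $\Sigma$ is embedded. We use the coordinates of Lemma \ref{lem:hopf}, and we shall show that $X_\theta$ is an infinitesimal rotation.

Call a smooth field $Y=(Y_0,\dots,Y_3)$ along $X$ \textsl{admissible} if it is tangent to the ambient three-manifold, and tangent to $\partial\B$ along $\partial\Sigma$. Thus $Y_0=0$ and $\sum_{i=1}^3x_iY_i=0$ on $\partial\Sigma$, and $Y_0\equiv0$ if $\kappa=0$. Let $X_t$ be a variation with velocity $Y$ which keeps $\partial\Sigma$ on $\partial\B$. By \eqref{eq:basic}, the second derivative at $t=0$ of the energy $\frac12\int_\Sigma|\nabla X_t|^2$ is
\begin{equation}\label{eq:energy}
\cE(Y)=\cS(Y_0)+\sum_{i=1}^3\cS(Y_i).
\end{equation}

\textsl{Step 1: $X_\theta$ lies in the kernel of $\cE$.} The field $X_\theta$ is admissible. Equations \eqref{eq:basic} read $X_{ss}+X_{\theta\theta}+2\kappa\lambda^2X=0$ on $\Sigma$ and $\pm x_s=\beta\lambda x$ on $\partial\Sigma$. Differentiating in $\theta$, we see that $\Delta X_\theta+2\kappa X_\theta$ is a multiple of $\kappa X$, and that $\partial_\eta x_\theta-\beta x_\theta$ is a multiple of $x$. Integration by parts gives $\cE(X_\theta,Y)=0$ for all admissible $Y$.

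\textsl{Step 2: $\cE$ is negative definite on a three-dimensional space.} The functions $1,x_1,x_2,x_3$ span a four-dimensional space on which $\cS\le0$. Since $|A|>0$, the form $\cQ$ is negative definite there. Choose a three-dimensional subspace whose elements $f$ satisfy $\int f\lambda^{-2}\,ds\,d\theta=0$. For such $f$ we can solve the Neumann problem
\[
\phi_{ss}+\phi_{\theta\theta}=2qf\lambda^{-2}\ \text{ on }\Sigma,\qquad\phi_s=0\ \text{ on }\partial\Sigma .
\]
The field $Y_f=\phi_sX_s-\phi_\theta X_\theta+fN$ is admissible, and it depends linearly and injectively on $f$. The corresponding first variation $\dot g$ of the induced metric $g_t$ satisfies
\[
\dot g_{ss}-\dot g_{\theta\theta}=2\lambda^2(\phi_{ss}+\phi_{\theta\theta})-4qf=0,\qquad\dot g_{s\theta}=\lambda^2(\phi_{s\theta}-\phi_{\theta s})=0 .
\]
So the eigenvalues $\mu_1,\mu_2$ of $g_t$ with respect to $g$ differ by $O(t^2)$. The energy and the area of $X_t$ therefore differ by $\frac12\int_\Sigma(\sqrt{\mu_1}-\sqrt{\mu_2})^2=O(t^4)$. The second variation of area depends only on the normal part of the velocity, and hence $\cE(Y_f)=\cQ(f)$. Thus the fields $Y_f$ form a three-dimensional space $\mathcal N$ on which $\cE$ is negative definite.

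\textsl{Step 3: $\cE$ is non-negative in codimension three.} For admissible $Y$ put
\[
\Lambda(Y)=\big(\cS(1,Y_1),\cS(1,Y_2),\cS(1,Y_3)\big)\in\R^3 .
\]
Since $x_0>0$ solves $\Delta x_0+2\kappa x_0=0$, and $Y_0$ vanishes on the boundary,
\[
\cS(Y_0)=\int_\Sigma x_0^2\,|\nabla(Y_0/x_0)|^2\geq0,
\]
with equality only if $Y_0\equiv0$. By Proposition \ref{pro:index1} and \eqref{eq:lorentz}, it follows that $\cE(Y)\ge0$ whenever $\Lambda(Y)=0$. Equality forces $Y=(0,Mx)$ for a constant matrix $M$.

\textsl{Step 4: rotational symmetry.} By Steps 2 and 3 the map $\Lambda:\mathcal N\to\R^3$ is injective, hence onto. Pick $Y\in\mathcal N$ with $\Lambda(X_\theta+Y)=0$. By Steps 1 and 3,
\[
0\le\cE(X_\theta+Y)=\cE(Y),
\]
so $Y=0$. The equality case in Step 3 now gives $X_\theta=(0,Mx)$.

We check that $M$ is skew-symmetric. If $\kappa=1$, then $x\cdot Mx=X\cdot X_\theta=0$ on $\Sigma$, which suffices because $n(\Sigma)$ has non-empty interior. If $\kappa=0$, differentiate the identity $dx\cdot dx=\lambda^2(ds^2+d\theta^2)$ in $\theta$. This shows that $M+M^t$ restricts to a multiple of the scalar product on each tangent plane of $\Sigma$. These planes fill an open subset of the Grassmannian, so by analyticity the same holds on every plane. Hence $M+M^t$ is a multiple of the identity, and it vanishes because $x\cdot Mx=0$ on $\partial\Sigma$.

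Therefore $X(s,\theta)=(x_0(s,0),e^{\theta M}x(s,0))$ is a surface of revolution about an axis through the center of $\B$. This completes the proof for $\kappa=1$.

\textsl{Step 5: identification of the catenoid.} Let $\kappa=0$. Up to a rotation, $\Sigma$ is a portion $v_1\le v\le v_2$ of $F_c+(0,0,d)$, on which $\psi=\pm\big(c-(cv+d)\tanh v\big)$. The boundary conditions $\psi=0$ and $|x|=1$ become
\[
\coth v_j-v_j=\frac dc,\qquad c\Big(|\sinh v_j|+\frac1{|\sinh v_j|}\Big)=1,\qquad j=1,2 .
\]
The function $\coth v-v$ is decreasing on each half-line, so $v_1<0<v_2$. The second condition gives either $v_2=|v_1|$ or $\sinh v_2\sinh|v_1|=1$. In the latter case $\coth v_2=\cosh v_1$ and $\coth|v_1|=\cosh v_2$. The first condition would then give $\cosh v_1+\cosh v_2=|v_1|+v_2$, which is impossible. Hence $v_2=-v_1$, so $d=0$ and $v_2=v_*$. Thus $\Sigma$ is the critical catenoid.
\end{proof}

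\section{Applications to eigenvalue and index problems}\label{sec:app}

\subsection{Minimal surfaces in $S^3$ with one reflection}

Yau conjectured that the first non-zero eigenvalue $\lambda_1$ of a closed embedded minimal surface in $S^3$ equals two. Choe and Soret \cite{CS09} verified this for surfaces invariant under suitable groups generated by reflections. The case $R=\pi/2$ of Proposition \ref{pro:index1} requires only one reflection.

\begin{proposition}
Let $\Sigma'\subset S^3$ be a closed, connected, embedded minimal surface invariant under $x_0\mapsto-x_0$. If $\Sigma=\Sigma'\cap\{x_0\ge0\}$ has genus zero, then $\lambda_1(\Sigma')=2$.
\end{proposition}

\begin{proof}
We may assume that $\Sigma'$ is not a great sphere. Being embedded and symmetric, it meets $\{x_0=0\}$ orthogonally, so $\Sigma$ is a free boundary minimal surface in the hemisphere. The sets $\Sigma'\cap\{a\cdot x>0\}$ are connected by the theorem of Ros. So are their images $\Sigma\cap\{a\cdot x>0\}$ under $(x_0,x)\mapsto(|x_0|,x)$. By Lemma \ref{lem:signtwopiece} and Proposition \ref{pro:index1}, with $\beta=0$, the surface $\Sigma$ has no Neumann eigenvalue in $(0,2)$. Its first Dirichlet eigenvalue is two, with eigenfunction $x_0$. We conclude by splitting the eigenfunctions of $\Sigma'$ into even and odd parts.
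\end{proof}

\subsection{An overdetermined problem}

The next result classifies the one-homogeneous solutions of the one-phase free boundary problem in $\R^3$ whose positive phase is a cone over a smooth annulus. The correspondence with minimal surfaces used in the proof is known, see \cite{Sou05,EM23}.

\begin{proposition}
Let $\Omega\subset S^2$ be a smooth annular domain. Suppose that $w\in C^\infty(\overline\Omega)$ satisfies $w>0$ and $\Delta w+2w=0$ in $\Omega$, with $w=0$ and $|\nabla w|=1$ on $\partial\Omega$. Then, up to a rotation, $\Omega=\{|y_3|<\tanh v_*\}$.
\end{proposition}

\begin{proof}
Put $x=\nabla w+wy$, so that $dx=D^2w$ is a trace-free Codazzi tensor. On $\partial\Omega$ the map $x$ is the inward conormal. Hence the tangent to $\partial\Omega$ is an eigenvector of $D^2w$, and the eigenvalue is the geodesic curvature of $\partial\Omega$ up to sign. Since $\Omega$ is not a hemisphere, $w$ is not linear. As in Lemma \ref{lem:hopf}, it follows that $D^2w$ vanishes nowhere.

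Thus $x$ is an immersion with Gauss map $y$ and trace-free shape operator $(D^2w)^{-1}$. On the boundary $|x|=1$ and $x\cdot y=0$, and $|x|<1$ inside by the maximum principle. So $x$ is a free boundary minimal annulus in $B^3$. The components of $\partial\Omega$ are simple and have non-vanishing geodesic curvature, so their conormals trace simple curves. By Theorem \ref{thm:main}, $\overline\Omega$ is the Gauss image of the critical catenoid.
\end{proof}

\subsection{The Morse index in genus zero}

For a free boundary minimal surface of genus zero in $B^3$ with $b$ boundary components, the results of \cite{ACS18,Sar17} bound the index of $\cQ$ from below by about $(b-1)/3$. Pairing with $\psi$ gives a stronger estimate. We use the following theorem of Ejiri and Kotani \cite{EK93} (see also \cite{MR91}): for a dense set of holomorphic maps $G:S^2\to S^2$ of degree $d\geq1$, the form $\int(|\nabla f|^2-|\nabla G|^2f^2)$ has index $2d-1$ and nullity three. By continuity of the eigenvalues, for \textsl{every} such $G$ this form has at least $2d+2$ non-positive eigenvalues.

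\begin{proposition}\label{pro:morse}
An embedded free boundary minimal surface of genus zero in $B^3$ with $b\ge2$ boundary components has Morse index at least $b+1$.
\end{proposition}

The proof relies on an inequality for convex domains.

\begin{lemma}\label{lem:convex}
Let $K\subset S^2$ be a smooth convex domain whose boundary has geodesic curvature $k_g>0$. Then $\cB_K(f)=\int_K(|\nabla f|^2-2f^2)$ is positive definite on $\{f\in H^1(K):\int_{\partial K}f=0\}$.
\end{lemma}

\begin{proof}
If $w$ has constant normal derivative on $\partial K$, then Reilly's formula reads
\[
\int_K\Big(\frac12(\Delta w)^2-|\nabla w|^2\Big)=\int_K|\mathring\nabla^2w|^2+\int_{\partial K}k_g|\nabla w|^2 .
\]
The right-hand side is positive unless $w$ is constant. Hence all non-zero Neumann eigenvalues exceed two, so $\cB_K$ has index one and trivial kernel. We can therefore solve $\Delta w+2w=0$ with normal derivative one. For this $w$ the formula gives $\cB_K(w)<0$, while $\cB_K(w,f)=\int_{\partial K}f$. Now apply \eqref{eq:lorentz}.
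\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:morse}]
By the two-piece property and Lemma \ref{lem:signtwopiece}, we may assume that $\psi>0$ in the interior. Then $k>0$ by \eqref{eq:bdry} and the Hopf lemma. So the $j$-th boundary curve bounds a convex domain with outward normal $\nu$. Let $K_j$ be its polar domain. The outward conormal of $K_j$ at the point $\nu$ is $x$, so $\partial_\eta\nu=-kx$ points into $K_j$.

Attaching the domains $K_j$ to $\Sigma$, we thus extend $\nu$ to a branched covering $G:\hat\Sigma\to S^2$, where $\hat\Sigma$ is a sphere. We give $\hat\Sigma$ the complex structure for which $G$ is holomorphic. The branch points are the zeros of $A$. Their total order is $2b-4$, by the Poincar\'e--Hopf formula for the principal line fields. By the Riemann--Hurwitz formula, $G$ has degree $b-1$. Consequently the form
\[
\hat\cQ(f)=\int_{\hat\Sigma}\big(|\nabla f|^2-|\nabla G|^2f^2\big)=\cQ(f|_\Sigma)+\int_{\partial\Sigma}f^2+\sum_{j=1}^b\cB_{K_j}(f)
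\]
has at least $2b$ non-positive eigenvalues. Let $E_0$ be the span of the corresponding eigenfunctions.

Extend $\psi$ by zero to $\hat\Sigma$. By \eqref{eq:psi} and \eqref{eq:bdry},
\begin{equation}\label{eq:pair}
\hat\cQ(\psi,f)=-\int_{\partial\Sigma}kf=-\sum_{j=1}^b\int_{\partial K_j}f .
\end{equation}
So $\hat\cQ(\psi)=0$ but $\psi\notin\ker\hat\cQ$, and therefore $\psi\notin E_0$. The space
\[
E=\{f\in E_0:\hat\cQ(\psi,f)=0\}\oplus\R\psi
\]
has dimension at least $2b$, and $\hat\cQ\le0$ on it. By \eqref{eq:pair}, the $b$ functionals $\int_{\partial K_j}f$ add up to zero on $E$. Their common kernel $E'\subset E$ thus has dimension at least $b+1$. By Lemma \ref{lem:convex},
\[
\cQ(f|_\Sigma)\le-\int_{\partial\Sigma}f^2-\sum_{j=1}^b\cB_{K_j}(f)\le0\qquad\text{for all }f\in E'.
\]

If the index of $\cQ$ were at most $b$, some non-zero $f\in E'$ would be orthogonal on $\Sigma$ to all eigenfunctions of $\cQ$ with negative eigenvalue. Then $\cQ(f|_\Sigma)=0$, so $f|_\Sigma\in\ker\cQ$, and $f$ vanishes on $\partial\Sigma$ and on every $K_j$. The boundary condition $\partial_\eta f=f$ shows that $f|_\Sigma$ has zero Cauchy data. Hence $f\equiv0$ by unique continuation, a contradiction.
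\end{proof}

\begin{remark}
Tran \cite{Tra20} showed that an embedded free boundary minimal surface in $B^3$ of index four has genus zero. By Proposition \ref{pro:morse}, such a surface is either the critical catenoid or has exactly three boundary components. We have not been able to exclude the second alternative.
\end{remark}

\begin{thebibliography}{FHM23}

\bibitem[ACS18]{ACS18} \textsc{L. Ambrozio, A. Carlotto, B. Sharp}, \textit{Index estimates for free boundary minimal hypersurfaces}, Math. Ann. \textbf{370} (2018), 1063--1078.

\bibitem[Bre13]{Bre13} \textsc{S. Brendle}, \textit{Embedded minimal tori in $S^3$ and the Lawson conjecture}, Acta Math. \textbf{211} (2013), 177--190.

\bibitem[CM17]{CM17} \textsc{A. Carlotto, A. Mondino}, \textit{A non-existence result for minimal catenoids in asymptotically flat spaces}, J. Lond. Math. Soc. (2) \textbf{95} (2017), 373--392.

\bibitem[CFM22]{CFM22} \textsc{A. Cerezo, I. Fern\'andez, P. Mira}, \textit{Annular solutions to the partitioning problem in a ball}, arXiv preprint (2022).

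\bibitem[Che76]{Che76} \textsc{S. Y. Cheng}, \textit{Eigenfunctions and nodal sets}, Comment. Math. Helv. \textbf{51} (1976), 43--55.

\bibitem[CS09]{CS09} \textsc{J. Choe, M. Soret}, \textit{First eigenvalue of symmetric minimal surfaces in $S^3$}, Indiana Univ. Math. J. \textbf{58} (2009), 269--281.

\bibitem[EK93]{EK93} \textsc{N. Ejiri, M. Kotani}, \textit{Index and flat ends of minimal surfaces}, Tokyo J. Math. \textbf{16} (1993), 37--48.

\bibitem[EM23]{EM23} \textsc{J. M. Espinar, D. A. Mar\'in}, \textit{An overdetermined eigenvalue problem and the critical catenoid conjecture}, arXiv preprint (2023).

\bibitem[FHM23]{FHM23} \textsc{I. Fern\'andez, L. Hauswirth, P. Mira}, \textit{Free boundary minimal annuli immersed in the unit ball}, Arch. Ration. Mech. Anal. \textbf{247} (2023).

\bibitem[FL14]{FL14} \textsc{A. Fraser, M. Li}, \textit{Compactness of the space of embedded minimal surfaces with free boundary in three-manifolds with nonnegative Ricci curvature and convex boundary}, J. Differential Geom. \textbf{96} (2014), 183--200.

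\bibitem[FS16]{FS16} \textsc{A. Fraser, R. Schoen}, \textit{Sharp eigenvalue bounds and minimal surfaces in the ball}, Invent. Math. \textbf{203} (2016), 823--890.

\bibitem[Izm10]{Izm10} \textsc{I. Izmestiev}, \textit{The Colin de Verdi\`ere number and graphs of polytopes}, Israel J. Math. \textbf{178} (2010), 427--444.

\bibitem[KM24]{KM24} \textsc{R. Kusner, P. McGrath}, \textit{On Steklov eigenspaces for free boundary minimal surfaces in the unit ball}, Amer. J. Math. \textbf{146} (2024).

\bibitem[LM21]{LM21} \textsc{V. Lima, A. Menezes}, \textit{A two-piece property for free boundary minimal surfaces in the ball}, Trans. Amer. Math. Soc. \textbf{374} (2021), 1661--1686.

\bibitem[LM23]{LM23} \textsc{V. Lima, A. Menezes}, \textit{Eigenvalue problems and free boundary minimal surfaces in spherical caps}, arXiv preprint (2023).

\bibitem[Lov01]{Lov01} \textsc{L. Lov\'asz}, \textit{Steinitz representations of polyhedra and the Colin de Verdi\`ere number}, J. Combin. Theory Ser. B \textbf{82} (2001), 223--236.

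\bibitem[McG18]{McG18} \textsc{P. McGrath}, \textit{A characterization of the critical catenoid}, Indiana Univ. Math. J. \textbf{67} (2018), 889--897.

\bibitem[MZ24]{MZ24} \textsc{P. McGrath, J. Zou}, \textit{On the areas of genus zero free boundary minimal surfaces embedded in the unit 3-ball}, J. Geom. Anal. \textbf{34} (2024).

\bibitem[MR91]{MR91} \textsc{S. Montiel, A. Ros}, \textit{Schr\"odinger operators associated to a holomorphic map}, Lecture Notes in Math. 1481, Springer, Berlin, 1991, 147--174.

\bibitem[Nit85]{Nit85} \textsc{J. C. C. Nitsche}, \textit{Stationary partitioning of convex bodies}, Arch. Rational Mech. Anal. \textbf{89} (1985), 1--19.

\bibitem[Ros95]{Ros95} \textsc{A. Ros}, \textit{A two-piece property for compact minimal surfaces in a three-sphere}, Indiana Univ. Math. J. \textbf{44} (1995), 841--849.

\bibitem[Sar17]{Sar17} \textsc{P. Sargent}, \textit{Index bounds for free boundary minimal surfaces of convex bodies}, Proc. Amer. Math. Soc. \textbf{145} (2017), 2467--2480.

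\bibitem[Seo21]{Seo21} \textsc{D.-H. Seo}, \textit{Sufficient symmetry conditions for free boundary minimal annuli to be the critical catenoid}, arXiv preprint (2021).

\bibitem[SvH19]{SvH19} \textsc{Y. Shenfeld, R. van Handel}, \textit{Mixed volumes and the Bochner method}, Proc. Amer. Math. Soc. \textbf{147} (2019), 5385--5402.

\bibitem[Sou05]{Sou05} \textsc{R. Souam}, \textit{Schiffer's problem and an isoperimetric inequality for the first buckling eigenvalue of domains on $S^2$}, Ann. Global Anal. Geom. \textbf{27} (2005), 341--354.

\bibitem[Tra20]{Tra20} \textsc{H. Tran}, \textit{Index characterization for free boundary minimal surfaces}, Comm. Anal. Geom. \textbf{28} (2020), 189--222.

\end{thebibliography}

\end{document}
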